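\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\renewcommand{\P}{{\mathcal P}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1.}\ }
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\begin{document}
\title{A metal--insulator transition for the Maryland model on a sublattice}
\author{Claude}
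\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $H_0+\lambda 1_\Gamma(n)\cot(\pi(\omega\cdot n+\theta))$
on $\Z^d$, $d\ge3$, where $\Gamma$ is a proper sublattice and $H_0$ is
translation invariant with rapidly decaying hopping. For every $\lambda>0$,
almost every $\omega$ and $\theta$, and typical $H_0$, the spectrum is purely
absolutely continuous on an explicit finite union of intervals and pure point
on the rest of the real line. The time evolution has no ballistic component.
\end{abstract}
\maketitle

\section{Introduction}
We study the operator
\begin{equation}\label{eq:H}
(H_\theta\psi)_n=\sum_{m\in\Z^d}\eps_{n-m}\psi_m+
\lambda\,1_\Gamma(n)\cot(\pi(\omega\cdot n+\theta))\,\psi_n,\qquad n\in\Z^d,
\end{equation}
in $l^2(\Z^d)$. Here $\Gamma\subset\Z^d$ is a subgroup of finite index $\nu$,
$\lambda>0$ is the coupling constant, $\omega\in\R^d$ is the frequency, and the
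phase $\theta\in\T=\R/\Z$ is such that $\omega\cdot n+\theta\notin\Z$ for
$n\in\Gamma$. The {\it dispersion} $\eps(k)=\sum_n\eps_ne^{2\pi in\cdot k}$ is
a real even function in $C^\infty(\T^d)$.

For $\Gamma=\Z^d$, this is the Maryland model~\cite{GFP}, a solvable relative of
the Anderson model. With nearest neighbor hopping on the line, its spectral type
is known for all values of the parameters~\cite{JL}, and its solutions obey an
exact renormalization formula, found by Fedotov and Sandomirskiy~\cite{FS} with
a view to the spectrum and the time evolution. However, the model misses the
main feature of the Anderson problem. For Diophantine $\omega$, its spectrum is
pure point in every dimension and at every coupling~\cite{FP,Si}. There is no
metallic phase and no mobility edge.

We prove that both appear, for typical dispersions, as soon as $d\ge3$ and
$\Gamma\ne\Z^d$. From now on, $\nu\ge2$. Put
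$$
G=\{\gamma\in\T^d:\ \gamma\cdot n\in\Z\ \text{ for all } n\in\Gamma\}.
$$
This is a group of order $\nu$. We call the points of the compact set
\begin{equation}\label{eq:B}
\B=\{E\in\R:\ \eps(k)=\eps(k+\gamma)=E\ \text{ for some }
k\in\T^d,\ \gamma\in G\setminus\{0\}\}
\end{equation}
the {\it Bragg energies}. At such an energy, a difference of two plane waves
vanishes on $\Gamma$.

Below, $|\cdot|$ is the maximum norm of a vector or a matrix, or the
corresponding distance to zero on a torus. We say that $\omega$ is of
{\it Roth type} if, for every $\delta>0$, there is $c>0$ such that
\begin{equation}\label{eq:Roth}
|\omega\cdot n|_{\T}\ge c|n|^{-d-\delta},\quad
|j\omega|_{\T^d}\ge c|j|^{-1/d-\delta},\qquad
n\in\Z^d\setminus\{0\},\ j\in\Z\setminus\{0\}.
\end{equation}
Almost all vectors are of Roth type, and so are all algebraic ones with
$1,\omega_1,\dots,\omega_d$ rationally independent~\cite{Sch}.

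To say what a typical dispersion is, fix $\chi\in C_0^\infty(\R^d)$ such that
$0\le\chi\le1$, $\chi(x)=1$ for $|x|\le1$ and $\chi(x)=0$ for $|x|\ge2$. Put
$$
\chi_0(x)=\chi(x/2),\qquad \chi_i(x)=x_i\,\chi(x/2),\ \ 1\le i\le d,\qquad
\chi_{d+1}(x)=\chi(x).
$$
Fix $\sigma_*>0$ and, for $m\ge3$, let $\ell_m=2^{-m}/\nu$,
$\sigma_m=\sigma_*\exp(-\ell_m^{-1/12})$ and
$\Lambda_m=\ell_m\Z^d/\Z^d$. Note that $G\subset\Lambda_m$. Given a real even
$\eps^0\in C^\infty(\T^d)$, we consider
\begin{equation}\label{eq:eps}
\eps(k)=\eps^0(k)+f(k)+f(-k),\qquad
f(k)=\sum_{m\ge3}\sigma_m\sum_{p\in\Lambda_m}\sum_{i=0}^{d+1}
a_{m,p,i}\,\chi_i\Big(\frac{k-p}{\ell_m}\Big),
\end{equation}
where the coefficients $a=(a_{m,p,i})$ are independent and uniformly distributed
in $[-1,1]$. We call $m$ the {\it level} of $a_{m,p,i}$. The series converges in
every $C^r$, uniformly in $a$, and $f$ is $O(\sigma_*)$ in each of these spaces.

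Our main result is
\begin{Th}\label{th:main}
Let $d\ge3$, $\nu\ge2$, $\lambda>0$, and let $\omega$ be of Roth type. For any
$\eps^0$ and $\sigma_*$, and for almost all $a$, the following holds.
\begin{enumerate}
\item The set $\B$ is a non-empty finite union of intervals of positive length.
\item For all $\theta$, the spectrum of $H_\theta$ in $\R\setminus\B$ is pure
point, and the corresponding eigenfunctions decay faster than any power of $|n|$.
\item For almost all $\theta$, the spectrum of $H_\theta$ is the whole line,
and it is purely absolutely continuous on $\B$.
\end{enumerate}
\end{Th}
So the mobility edges are the endpoints of $\B$, and they do not depend on
$\lambda$ or $\omega$. As $\eps^0$ is arbitrary, the dispersions covered by the
theorem form a prevalent set in the sense of~\cite{HSY}. For example, let
$\eps^0=2\sum_i\cos2\pi k_i$ be the symbol of the lattice Laplacian, and let
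$\Gamma=2\Z\times\Z^{d-1}$. For small $\sigma_*$, there are exactly two mobility
edges, and they equal $\pm2(d-1)+O(\sigma_*)$.

The absolutely continuous spectrum is not due to free propagation. Put
$$
p_T(n)=\int_0^1d\theta\ \frac2T\int_0^\infty
e^{-2t/T}\,|(e^{-itH_\theta}\delta_0)_n|^2\,dt .
$$
\begin{Th}\label{th:velocity}
Let $\eps$ be any dispersion, and let $1,\omega_1,\dots,\omega_d$ be rationally
independent. For every $v>0$, \ $\sum_{|n|\ge vT}p_T(n)\to0$ as $T\to\infty$.
\end{Th}
The perturbation $f$ is used in an essential way. We do not prove absolute
continuity for a prescribed dispersion, in particular for the Laplacian itself,
nor for $d=2$.

Let us compare these results with earlier work. The reduction of the Maryland
model to a scalar cocycle by the Cayley transform comes from~\cite{GFP,FP,Si},
and statement (2) of Theorem~\ref{th:main} follows their argument. The
one-dimensional model with $\Gamma=2\Z$ was solved in~\cite{HX}; it has no
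absolutely continuous spectrum. Such spectrum is known for the surface Maryland
model, see~\cite{BBP}, where it is carried by waves that leave the support of
the potential. For bounded multidimensional quasi-periodic potentials, it was
obtained by perturbing plane waves~\cite{Kr,KPS1}, and in the setting
of~\cite{KPS1} the transport is ballistic~\cite{KPS2}. Exact mobility edges for
separable multidimensional models are derived by duality in~\cite{ZLL}. Examples
with absolutely continuous spectrum and slow transport were constructed
in~\cite{BS}.

For independent random potentials on a sublattice, Elgart and Sodin~\cite{ES}
traced the breakdown of localization to solutions that vanish on $\Gamma$, see
also~\cite{KK,HKK}. They conjectured that absolutely continuous spectrum appears
at large coupling if $d\ge3$. Theorem~\ref{th:main} is a quasi-periodic
counterpart of this conjecture. For the Anderson model with $d\ge3$, the
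preprint~\cite{OAI} obtains an interval of absolutely continuous spectrum at weak
disorder, without locating a mobility edge. We do not use these results. As far
as we know, absolutely continuous spectrum has not been established before for a
Maryland potential with a Diophantine frequency on a set of positive density.

The proof rests on the following observation. For $E\in\B$, the Cayley cocycle
is singular on a set of codimension two in $\T^d$. An orbit of length $t$
passes very close to this set at many places, and each passage changes the phase
of the cocycle by a quantity of order one. Perturbations of $\eps$ with disjoint
supports make about $\ln^2t$ of these passages independent. As a result, the
averages of the cocycle are square summable. Randomizing a curve in order to
decouple lattice points near it is an idea of Sinai and Major~\cite{Sin,Ma}.
Square summable correlations were derived from singularities, by a different
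method, in~\cite{FFK}.

In Section~\ref{sec:cocycle}, we express the resolvent through the cocycle.
In Section~\ref{sec:proofs}, we state the key estimate,
Theorem~\ref{th:key}, and prove Theorems~\ref{th:main} and~\ref{th:velocity}.
The key estimate is obtained in Section~\ref{sec:decay}.

\section{The Cayley cocycle}\label{sec:cocycle}
In this section, $\eps$ is an arbitrary dispersion, and
$1,\omega_1,\dots,\omega_d$ are rationally independent. We compute the resolvent
and deduce criteria for the two types of spectrum.

\subsection{The resolvent}
We identify a sequence $\psi$ with $\psi(k)=\sum_n\psi_ne^{2\pi in\cdot k}$.
Then $H_\theta=H_0+V$, where $H_0$ is the multiplication by $\eps(k)$ and $V$ is
the potential. The space $l^2(\Gamma)$ consists of the $G$-invariant functions,
and the projection $P$ onto it is the averaging over $G$. Let
$\zeta=e^{2\pi i\theta}$ and $(Z\psi)_n=\zeta e^{2\pi i\omega\cdot n}\psi_n$, so
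that $(Z\psi)(k)=\zeta\psi(k+\omega)$.

For $\im z\ge0$, put $R_\gamma(k)=\eps(k+\gamma)-z$ and
\begin{equation}\label{eq:u}
g=\frac1\nu\sum_{\gamma\in G}\frac1{R_\gamma}=\frac S\Pi,\qquad
\Pi=\prod_{\gamma\in G}R_\gamma,\qquad
u=\frac{1+i\lambda g}{1-i\lambda g}=\frac{\Pi+i\lambda S}{\Pi-i\lambda S}.
\end{equation}
Here $S$ is a polynomial in the $R_\gamma$. If $\im z>0$, then $\im g>0$ and
$\max|u|<1$. If $z=E$ is real, then $\Pi-i\lambda S$ vanishes exactly at the
points where at least two of the $R_\gamma$ do. There we set $u=1$, so that
$|u|=1$ everywhere. Such points exist if and only if $E\in\B$.

The function $u$ is even and $G$-invariant, and $u(k)$ depends only on the
values of $\eps$ on $k+G$. For $t=0,1,2,\dots$, we define the cocycle and its
averages by
$$
u^{(t)}(k)=\prod_{j=1}^tu(k+j\omega),\qquad c_t(z)=\int_{\T^d}u^{(t)}(k)\,dk .
$$
\begin{Le}\label{le:res}
Let $\im z>0$ and $\psi=(H_\theta-z)^{-1}\delta_0$. Then
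\begin{gather}
\label{eq:res}
\psi=(1-\zeta)\,\alpha\sum_{t\ge0}\zeta^tu^{(t)},\qquad
\alpha=\frac1{(\eps-z)(1-i\lambda g)},\\
\label{eq:Green}
\im\psi_0=\frac{\sin^2\pi\theta}\lambda\Big(1+2\re\sum_{t\ge1}\zeta^tc_t(z)\Big).
\end{gather}
\end{Le}
\begin{proof}
Define $\psi$ by~\eqref{eq:res}, and put $\varphi=\psi/\alpha$ and
$w=(\eps-z)\psi$. Then $\varphi,w\in l^2(\Gamma)$ and $P\psi=gw$. Hence
$\varphi=w-i\lambda P\psi$ and $u\varphi=w+i\lambda P\psi$. The identity
$\varphi-Zu\varphi=(1-\zeta)\delta_0$ now reads
$$
(1-Z)w-i\lambda(1+Z)P\psi=(1-\zeta)\delta_0 .
$$
Dividing its $n$th component by $1-\zeta e^{2\pi i\omega\cdot n}$, $n\in\Gamma$,
we get $w+V\psi=\delta_0$. So $V\psi\in l^2$ and $(H_\theta-z)\psi=\delta_0$.
Finally,
$$
\psi_0=\frac1{2i\lambda}\int(u-1)\varphi\,dk=
\frac{1-\zeta}{2i\lambda}\Big(-1+(\bar\zeta-1)\sum_{t\ge1}\zeta^tc_t\Big),
$$
which gives~\eqref{eq:Green}.
\end{proof}

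\subsection{A criterion for absolute continuity}
\begin{Pro}\label{pro:ac}
For almost all $\theta$, the spectrum of $H_\theta$ is $\R$. Assume that the
numbers $\eps(k+\gamma)$, $\gamma\in G$, are distinct for almost all $k$, and
that $\sum_t|c_t(E)|^2<\infty$ for almost all $E$ in a Borel set $B$. Then, for
almost all $\theta$, the spectrum is purely absolutely continuous on $B$.
\end{Pro}
\begin{proof}
Let $\mu_\theta$ be the spectral measure of $\delta_0$. On $\R\times\T$, consider
the measure
$\mathcal M=\pi\lambda\,(\sin\pi\theta)^{-2}\,\mu_\theta(dE)\,d\theta$.
By~\eqref{eq:Green},
$$
\frac1\pi\int\frac{\im z}{|E-z|^2}\,e^{-2\pi it\theta}\,d\mathcal M=c_t(z),
\qquad t\ge0 .
$$
The function $c_t$ is bounded and analytic for $\im z>0$. By dominated
convergence, $c_t(E+i0)=c_t(E)$ for almost all $E$. So $c_t(z)$ is the Poisson
integral of $c_t(E)$, and the projection of $e^{-2\pi it\theta}\mathcal M$ on
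$\R$ equals $c_t(E)\,dE$. As $c_0=1$, we can write
$\mathcal M=\rho_E(d\theta)\,dE$, where, for almost all $E$, $\rho_E$ is a
probability measure with the Fourier coefficients $c_t(E)$, $t\ge0$.

In particular, the spectral projection of $H_\theta$ on any open interval is
non-zero for a set of $\theta$ of positive measure. For $n\in\Gamma$, the
operator $H_{\theta+\omega\cdot n}$ is a translate of $H_\theta$. So this set has
full measure, and the first statement follows.

For almost all $E\in B$, the measure $\rho_E$ has a density in $L^2$. Thus
$\mathcal M$ is absolutely continuous on $B\times\T$, and, for almost all
$\theta$, $\mu_\theta$ is absolutely continuous on $B$. By translation, the same
is true for the spectral measures of all $\delta_n$, $n\in\Gamma$. Let $\psi$
belong to the spectral subspace of a Lebesgue null subset of $B$. Then
$P(H_\theta-z)^{-1}\psi=0$ for non-real $z$, and therefore
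$(H_\theta-z)^{-1}\psi=(H_0-z)^{-1}\psi$. It follows that, for almost all $k$,
$$
\sum_{\gamma\in G}\frac{\psi(k+\gamma)}{\eps(k+\gamma)-z}=0
$$
for a dense set of $z$. The poles being distinct, $\psi=0$.
\end{proof}

\subsection{Energies outside $\B$}
\begin{Pro}\label{pro:pp}
If $\omega$ is of Roth type, statement {\rm(2)} of Theorem~\ref{th:main} holds
for any dispersion.
\end{Pro}
\begin{proof}
For spectrally almost all $E$, the equation $H_\theta\psi=E\psi$ has a non-zero
polynomially bounded solution. This is the standard expansion in generalized
eigenfunctions, see~\cite{CFKS}: if $\mu_{nm}$ are the matrix elements of the
spectral resolution, such solutions are given by the densities of $\mu_{nm}$ with
respect to $\sum_n(1+|n|)^{-d-1}\mu_{nn}$. As the set of eigenvalues is
countable, it suffices to show that, for $E\notin\B$, any such solution $\psi$
is a smooth function of $k$.

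The sequence $w=-V\psi=(H_0-E)\psi$ is polynomially bounded and supported by
$\Gamma$. In the sense of distributions, $R_\gamma\,\psi(\cdot+\gamma)=w$ for
all $\gamma\in G$, and so $\Pi\,P\psi=Sw$. The function $u$ is smooth. For
$\varphi=w-i\lambda P\psi$, we get $u\varphi=w+i\lambda P\psi$. Together with
$w=-V\psi$, this gives $\varphi=Zu\varphi$.

The function $\Pi-i\lambda S$ has no zeros for $z=E+is$, $s\ge0$, and it is
asymptotic to $(-z)^\nu$ as $s\to\infty$. So it has a smooth logarithm on $\T^d$,
and $u=e^{i\phi}$ with a smooth real $\phi$. Let $\phi_0$ be the mean of $\phi$.
By~\eqref{eq:Roth}, there is a smooth $h$ such that
$h(k+\omega)-h(k)=\phi(k+\omega)-\phi_0$. Then $e^{ih}\varphi$ is invariant
under $e^{i\phi_0}Z$, and thus has at most one non-zero Fourier coefficient.
Hence $\varphi$, $w$ and $P\psi$ are smooth.

It follows that $\psi$ is smooth where $R_0\ne0$. Near a zero of $R_0$, the other
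$R_\gamma$ do not vanish. So, there, $\psi(\cdot+\gamma)$ is smooth for
$\gamma\ne0$, and so is $\psi=\nu P\psi-\sum_{\gamma\ne0}\psi(\cdot+\gamma)$.
\end{proof}

\section{Spectrum and transport}\label{sec:proofs}
Here we describe the singular set of $u$ for a typical dispersion, state the key
estimate, and prove the two theorems from the introduction.

\subsection{Regular Bragg energies}
Let $d\ge3$, and let $\eps$ be given by~\eqref{eq:eps}. Put
$X=\{k\in\T^d:2k\notin G\}$. The complement of $X$ is finite. For $k\in X$, the
$2\nu$ points $\pm k+\gamma$, $\gamma\in G$, are distinct.
\begin{Def}\label{def:reg}
An energy $E$ is {\it regular} if there are $\gamma\in G\setminus\{0\}$ and
$k_1,\dots,k_d\in X$ with the following properties. At each $k_i$, the functions
$R_0$ and $R_\gamma$ vanish and have linearly independent gradients, and the
other $R_{\gamma'}$ do not vanish. The vectors $\nabla(R_0+R_\gamma)(k_i)$,
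$1\le i\le d$, form a basis of $\R^d$.
\end{Def}
\begin{Le}\label{le:generic}
{\rm(i)} Almost surely, for each $\gamma\in G\setminus\{0\}$, the set
$Y_\gamma=\{k:\eps(k)=\eps(k+\gamma)\}$ is a non-empty smooth compact
hypersurface, and $\eps$ is not constant on any of its components.

{\rm(ii)} Fix $E$. Almost surely, either $E\notin\B$ or $E$ is regular.
\end{Le}
\begin{proof}
If the $2N$ points $\pm q_1,\dots,\pm q_N$ are distinct, the coefficients of any
sufficiently high level vary the values and the gradients of $\eps$ at
$q_1,\dots,q_N$ independently. So each map considered below is, locally in its
domain, a submersion with respect to finitely many coefficients. Fix the other
coefficients and apply the parametric transversality theorem~\cite{GP}. As
countably many neighborhoods cover the domain, zero is almost surely a regular
value of each of these maps.

(i) First take the function $\eps(k)-\eps(k+\gamma)$ on $X$. Consider also a
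point $k\notin X$. If $k+\gamma\ne-k$, this function is almost surely non-zero at
$k$. If $k+\gamma=-k$, then $k\ne-k$, and its gradient $2\nabla\eps(k)$ is almost
surely non-zero. So $Y_\gamma$ is a hypersurface. It is not empty, since the
function has zero mean. Next, take the map
$$
X\times\R\ni(k,s)\mapsto\big(\eps(k)-\eps(k+\gamma),\
(1-s)\nabla\eps(k)+s\nabla\eps(k+\gamma)\big)\in\R^{d+1}.
$$
Its zeros are isolated. So $\eps|_{Y_\gamma}$ has at most countably many critical
points.

(ii) Almost surely, $\eps\ne E$ outside $X$. Take the maps $(R_0,R_\gamma)$ and
$(R_0,R_\gamma,R_{\gamma'})$ on $X$, with $0,\gamma,\gamma'$ distinct. We see
that, if $E\in\B$, then, for some $\gamma$, the points where only $R_0$ and
$R_\gamma$ vanish form a non-empty manifold $\Sigma$ of dimension $d-2\ge1$.
Finally, take the map
$$
(k_1,\dots,k_d,v)\mapsto\big(R_0(k_i),\ R_\gamma(k_i),\
v\cdot\nabla(R_0+R_\gamma)(k_i)\big)_{i=1}^d\in\R^{3d},
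$$
where $v\in S^{d-1}$, $k_i\in X$, and the sets $\pm k_i+G$ are disjoint for
different $i$. Its zero set has dimension $d(d-2)-1$, which is less than
$\dim\Sigma^d$. So almost every point of $\Sigma^d$ satisfies
Definition~\ref{def:reg}.
\end{proof}
In Section~\ref{sec:decay}, we prove
\begin{Th}\label{th:key}
Let $d\ge3$, and let $\omega$ be of Roth type. Fix $E$. For almost all $a$ such
that $E$ is regular, $\sum_t|c_t(E)|^2<\infty$.
\end{Th}

\subsection{Proof of Theorem~\ref{th:main}}
As $\B=\bigcup_{\gamma\ne0}\eps(Y_\gamma)$, statement (1) follows from
Lemma~\ref{le:generic}(i). Statement (2) is Proposition~\ref{pro:pp}. By
Lemma~\ref{le:generic}(ii), Theorem~\ref{th:key} and the Fubini theorem, almost
surely $\sum_t|c_t(E)|^2<\infty$ for almost all $E\in\B$. As the sets $Y_\gamma$
have measure zero, Proposition~\ref{pro:ac} gives statement (3).\qed

\subsection{Proof of Theorem~\ref{th:velocity}}
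It suffices to show that $\sum_n|e^{2\pi i\xi\cdot n/T}-1|^2p_T(n)\to0$ for each
$\xi\in\R^d$. We do this in four steps. The functions $u$, $\alpha$ and $\psi$
are taken at $z=E+i/T$. Their limits as $T\to\infty$ carry the index $E$.

\step{1} By the Plancherel theorem,
$p_T(n)=(\pi T)^{-1}\iint|\psi_n|^2\,dE\,d\theta$. The function
$(\pi T)^{-1}\sum_n|\psi_n|^2$ is the Poisson integral of $\mu_\theta$. So the
contribution of $|E|>E_0$ is small for large $E_0$, uniformly in $T\ge1$. Fix
$E_0$. Below, the norms are taken on $[-E_0,E_0]\times\T^d$, and $\|\cdot\|$ is
the $L^2$ norm. By~\eqref{eq:res} and the Parseval identity in $\theta$, we have
to prove that
\begin{equation}\label{eq:goal}
\frac1T\sum_{t\ge0}\|f_t(\cdot+\xi/T)-f_t\|^2\to0,\qquad f_t=\alpha u^{(t)} .
\end{equation}

\step{2} For fixed $k$, $u$ is a Blaschke product in $z$ with at most $\nu$ zeros
$z_l$. Using~\eqref{eq:u} and the inequality
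$1-\prod|b_l|^2\le\sum(1-|b_l|^2)$ for its factors, we get
\begin{equation}\label{eq:tau}
4\lambda\,P|\alpha|^2=T(1-|u|^2)\le\tau:=\sum_l\frac{4\,\im z_l}{|E-\bar z_l|^2},
\qquad\int_\R\tau\,dE\le4\pi\nu .
\end{equation}
Moreover, $T(1-|u|^2)\to\tau>0$, and
$|\nabla_ku|\le2\lambda\max|\nabla\eps|\,P|\alpha|^2$. By dominated convergence,
$\alpha\to\alpha_E$ in $L^2$ and $\nabla_k u\to\nabla_k u_E$ in $L^1$, where
$\nabla_k u_E$ is the pointwise gradient, defined almost everywhere. Therefore,
in $L^1$,
$$
h_T(k):=T\big(u(k+\xi/T)\,\overline{u(k)}-1\big)\ \to\
h:=-\tau+\overline{u_E}\ \xi\cdot\nabla_k u_E .
$$
The last term is imaginary and odd in $k$. So $\re h\le0$, and the mean of $h$
over $\T^d$ is $-\tau_0(E)$, where $\tau_0>0$ is the mean of $\tau$.

\step{3} Let $t=[sT]$ with a fixed $s>0$. The numbers $1+h_T/T$ and $e^{h/T}$
have modulus at most one. So the $L^1$ distance between
$$
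u^{(t)}(k+\xi/T)\,\overline{u^{(t)}(k)}=\prod_{j=1}^t\Big(1+\frac{h_T(k+j\omega)}T\Big)
\quad\text{and}\quad\exp\Big(\frac1T\sum_{j=1}^th(k+j\omega)\Big)
$$
is at most $s\|h_T-T(e^{h/T}-1)\|_{L^1}$, which tends to zero. By the ergodic
theorem, both functions tend to $e^{-s\tau_0}$ in $L^1$. Hence the scalar product
of $f_t(\cdot+\xi/T)$ and $f_t$ tends to $\iint|\alpha_E|^2e^{-s\tau_0}$. This
limit is the same as for $\xi=0$, and so $\|f_t(\cdot+\xi/T)-f_t\|\to0$. As
$\|f_t\|$ is bounded, the part of~\eqref{eq:goal} with $t<[sT]$ tends to zero for
every $s$.

\step{4} By~\eqref{eq:tau},
$4\lambda\|f_t\|^2=T(\|u^{(t)}\|^2-\|u^{(t+1)}\|^2)$. So the remaining part
of~\eqref{eq:goal} is at most $\lambda^{-1}\|u^{([sT])}\|^2$. By Step 3, this
tends to $\lambda^{-1}\int_{-E_0}^{E_0}e^{-s\tau_0}dE$, which is small for large
$s$.\qed

\section{Decay of the averages of the cocycle}\label{sec:decay}
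In this section, we prove Theorem~\ref{th:key}. We collect some preliminary
facts, discard the pairs of orbits that almost coincide, and split the cocycle
into independent factors. In the last subsection, we estimate one factor.

Fix $E$ and a sequence $a^*$ for which $E$ is regular. Let $\gamma$ and $k_i$ be
as in Definition~\ref{def:reg}. We shall find a neighborhood $\A$ of $a^*$ in the
product topology such that, for large $t$,
\begin{equation}\label{eq:key}
\E\big(1_\A\,|c_t(E)|^2\big)\le\frac C{tL^2},\qquad L=\ln t .
\end{equation}
The right-hand side is summable, and countably many such neighborhoods cover all
the sequences for which $E$ is regular. So~\eqref{eq:key} implies the theorem.

Throughout, $t$ is large, and $C$, $c$ are positive constants independent of $t$,
of $a\in\A$ and of the orbits considered. We put
$$
\beta=\frac1{10d},\qquad\kappa=\frac1d+\frac\beta{2d},\qquad\rho=t^{-3/5}.
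$$
Note that $\kappa<3/5$ and $8\beta<1/3$.

\subsection{Preliminaries}
\subsubsection{Orbits}
\begin{Le}\label{le:orbits}
{\rm(i)} Let $J\ge t^{1/2}$ and $t^{-2\beta}\le r\le1/4$. Any ball of radius $r$
contains at least $cJr^d$ and at most $CJr^d$ of the points $k+j\omega$,
$1\le j\le J$.

{\rm(ii)} If $|j|\le2t$, $\gamma'\in G$ and $(j,\gamma')\ne(0,0)$, then
$|j\omega+\gamma'|\ge ct^{-\kappa}$.
\end{Le}
\begin{proof}
Bound the indicator of the ball from both sides by rescaled copies of $\chi$, and
expand them in Fourier series. By~\eqref{eq:Roth}, the non-constant terms
contribute at most $C\sum_nr^d(1+r|n|)^{-3d}|n|^{d+1}\le Cr^{-d-1}$ to the count.
This is $o(Jr^d)$, since $2\beta(2d+1)<1/2$. Statement (ii) follows
from~\eqref{eq:Roth} and $\nu\gamma'=0$.
\end{proof}

\subsubsection{The neighborhood $\A$}
Put
$$
\RR=(R_0,R_\gamma),\qquad x=\tfrac12(R_0+R_\gamma),\qquad y=\tfrac12(R_0-R_\gamma).
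$$
We use $(x,y)$ as coordinates in the plane of values of $\RR$. The dispersion
depends continuously on $a$ in the $C^2$ norm. So we can choose small balls $U_i$
centered at $k_i$, and then a neighborhood $\A$ restricting only finitely many
coefficients, such that the following holds for all $a\in\A$.
\begin{enumerate}
\item[(A1)] For each $i$, the $2\nu$ sets $\pm U_i+\gamma'$, $\gamma'\in G$, are
disjoint. On $U_i$, $|R_{\gamma'}|\ge c$ for $\gamma'\ne0,\gamma$.
\item[(A2)] The map $\RR$ and some $d-2$ of the coordinates of $k$ form a
bi-Lipschitz diffeomorphism of $U_i$ onto its image, with uniform constants.
The map $\RR$ has a zero in the concentric ball $\frac14U_i$.
\item[(A3)] For each $\xi\in\R^d$, there is an index $i(\xi)$, independent of
$a$, such that $|\xi\cdot\nabla x|\ge c|\xi|$ on $U_{i(\xi)}$.
\end{enumerate}
By (A2), for $q\in\frac34U_i$ and $0<r\le s\le c$, the set
\begin{equation}\label{eq:tube}
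\{k:\ |k-q|\le s,\ |\RR(k)-\RR(q)|\le r\}
\end{equation}
can be covered by $C(s/r)^{d-2}$ balls of radius $r$, and contains at least
$c(s/r)^{d-2}$ disjoint balls of radius $cr$.

\subsubsection{The function $u$ near its singular set}
On $U_i$, we have
\begin{equation}\label{eq:g-loc}
\lambda g=\mu+\frac{2\lambda x}{\nu(x^2-y^2)},\qquad
\mu=\frac\lambda\nu\sum_{\gamma'\ne0,\gamma}\frac1{R_{\gamma'}},\qquad|\mu|\le C .
\end{equation}
Fix $\mu$ and regard $u$ as a function of $(x,y)$. For $0\le\eta'\le\eta$, put
$$
D=u(x+\eta',y)\,u(x-\eta',y)\,\overline{u(x,y)}^{\,2},\qquad
M(x,y)=\min\Big\{1,\ \frac{\eta^2}{(|x|+y^2)^2}\Big\}.
$$
Note that
\begin{equation}\label{eq:M}
\iint M\,dx\,dy\le C\eta^{3/2},\qquad\int\sup_yM\,dx\le4\eta,\qquad
M\le C\eta^2|\RR|^{-4}\ \text{ if }|\RR|\le1 .
\end{equation}
\begin{Le}\label{le:local}
Let $\eta$, $|x|$ and $|y|$ be sufficiently small, and let $y\ne0$. Then
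$|D-1|\le CM(x,y)$. Moreover, there is a set
$\mathcal T\subset\{|x|+y^2\le C\eta\}$, depending only on $\mu$ and $\eta$ and
of area at least $c\eta^{3/2}$, on which $|D-1|\ge1$ for $\eta'=\eta$.
\end{Le}
\begin{proof}
Put $w=i\lambda/(\nu(1-i\mu))$. This number lies in a fixed compact subset of the
upper half-plane. By~\eqref{eq:g-loc},
$$
1-i\lambda g=(1-i\mu)\,\frac{x^2-2wx-y^2}{x^2-y^2},\qquad
u=\frac{1+i\mu}{1-i\mu}\,B_1(x)B_2(x),\qquad B_l(x)=\frac{x-\bar z_l}{x-z_l},
$$
where $z_1=2w+O(y^2)$ and $z_2=-y^2/z_1$ are the roots of $x^2-2wx-y^2$. We have
$\im z_1\ge c$ and $cy^2\le\im z_2\le|z_2|\le Cy^2$. In particular,
$|x-z_2|\ge c(|x|+y^2)$. Since $|\partial_x^2\arg B_l|\le2|x-z_l|^{-2}$, we get
the first statement for $|x|+y^2\ge2\eta$. For $|x|+y^2<2\eta$, it is trivial.

With a small constant $c_1$, let
$$
\mathcal T=\{0<y^2\le c_1\eta,\quad|x-\re z_2-\im z_2|\le c_1\im z_2\}.
$$
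Its area is at least $c\eta^{3/2}$. On $\mathcal T$, we have $B_2(x)=i+O(c_1)$
and $B_2(x\pm\eta)=1+O(c_1)$. The contribution of $B_1$ to $D$ is $1+O(\eta^2)$.
So $D$ is close to $-1$.
\end{proof}

\subsection{Admissible pairs of orbits}
We have
\begin{equation}\label{eq:F}
|c_t|^2=\iint F\,dk\,dk',\qquad F=u^{(t)}(k)\,\overline{u^{(t)}(k')} .
\end{equation}
To take into account the symmetries of $u$, consider the sets
\begin{gather*}
\P_1=\{k+j\omega:1\le j\le t\}+G,\qquad\P_2=-\P_1,\\
\P_3=\{k'+j\omega:1\le j\le t\}+G,\qquad\P_4=-\P_3 .
\end{gather*}
Let $\P$ be their union, the points being counted with multiplicity.
\begin{Def}\label{def:adm}
The pair $(k,k')$ is {\it admissible} if there are an index $i$ and an interval
$I\subset[1,t]$ of $J\ge tL^{-8}$ integers with the following property. Put
\begin{equation}\label{eq:eta}
Q=\{k+j\omega:j\in I\},\qquad\eta=(L^2/J)^{2/3}.
\end{equation}
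For each $q\in Q\cap U_i$, there is at most one other point $q'\in\P\cap U_i$
with $|q'-q|<\rho$. If there is one, then $|x(q')-x(q)|\ge L^{1/2}\eta$ for all
$a\in\A$.
\end{Def}
The substitution $(k,k')\mapsto(k',k)$ replaces $F$ by $\overline F$. The
substitution $k'\mapsto-k'-(t+1)\omega$ preserves $F$ and interchanges $\P_3$ and
$\P_4$.
\begin{Le}\label{le:adm}
Outside a set of measure $C/(tL^2)$, each pair is admissible or becomes so after
one of these two substitutions.
\end{Le}
\begin{proof}
Call two sets close if the distance between them is less than $\rho$. Consider
four events: $\P_1$ is close to $\P_2$; $\P_3$ to $\P_4$; $\P_1$ to $\P_3$;
$\P_1$ to $\P_4$. They depend only on $2k$, $2k'$, $k'-k$ and $k+k'$,
respectively. So they are pairwise independent. Each has measure at most
$Ct\rho^d\le Ct^{-4/5}$. Discarding a set of measure $Ct^{-8/5}$, we can assume
that at most one of them occurs. Using the substitutions, we can also assume that
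$\P_1$ is not close to $\P_2$ or $\P_4$.

By Lemma~\ref{le:orbits}(ii), the distances between the points of $\P_1$ exceed
$\rho$. So, if $\P_1$ is not close to $\P_3$, we take $I=[1,t]$. Otherwise,
$$
k'-k=j_0\omega+\gamma_0+\xi,\qquad|j_0|<t,\quad\gamma_0\in G,\quad|\xi|<\rho .
$$
By the same lemma, the only point of $\P_3$ that can lie within $\rho$ of
$q=k+j\omega$ is $q+\xi$, and it belongs to $\P_3$ only if $1\le j-j_0\le t$.

If $|\xi|\ge L^2t^{-2/3}$, take $I=[1,t]$ and $i=i(\xi)$. By (A3),
$|x(q+\xi)-x(q)|\ge c|\xi|\ge cL^{2/3}\eta$. If $|j_0|\ge tL^{-8}$, take for $I$
the $|j_0|$ integers $j\in[1,t]$ such that $j-j_0\notin[1,t]$. The remaining
pairs have measure at most $CtL^{-8}(L^2t^{-2/3})^d\le C/(tL^2)$, as $d\ge3$.
\end{proof}
In view of~\eqref{eq:F} and Lemma~\ref{le:adm}, estimate~\eqref{eq:key} follows
from
\begin{Pro}\label{pro:F}
For admissible pairs, $|\E(1_\A F)|\le e^{-cL^2}$.
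\end{Pro}

\subsection{Independent factors}
Fix an admissible pair, and let $i$, $J$, $Q$ and $\eta$ be as in
Definition~\ref{def:adm}. Choose $m$ so that $L^{-11}\le\ell_m<2L^{-11}$, and
write $\ell=\ell_m$, $\sigma=\sigma_m$. Then
\begin{equation}\label{eq:sizes}
\sigma=t^{-o(1)},\qquad\sigma=o(\ell),\qquad\eta=t^{-2/3+o(1)},\qquad
t\eta^{3/2}\le L^{10}.
\end{equation}
For large $t$, the set $\A$ does not restrict the coefficients of level $m$.

Fix the coefficients of all the other levels, subject to $\A$. Consider the map
$\RR$ with the coefficients of level $m$ set to zero. By (A2), it has
$N\ge c\ell^{2-d}$ zeros in $\frac12U_i$ with mutual distances at least $20\ell$.
Choose points $p_1,\dots,p_N\in\Lambda_m$ within $\ell/2$ of these zeros. The
$h$th {\it block} consists of the $2(d+2)$ coefficients of level $m$ attached to
$p_h$ and $p_h+\gamma$. Fix also the coefficients of level $m$ that belong to no
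block.

Let $W_h$ be the ball of radius $4\ell$ centered at $p_h$. The $h$th block
affects $\eps$ only on $\pm W_h$ and $\pm(W_h+\gamma)$. So it affects $u$ only on
$\pm W_h+G$. By (A1), these sets are disjoint for different $h$. Using (A1) again
and the symmetries of $u$, we get
$$
F=F_0\prod_{h=1}^NF_h,\qquad F_h=\prod_{q\in\P\cap W_h}u(q)^{\pm1},
$$
where the exponent is $+1$ on $\P_1$, $\P_2$ and $-1$ on $\P_3$, $\P_4$. Here
$F_0$ is a constant of modulus one, and $F_h$ depends only on the $h$th block.
Therefore, Proposition~\ref{pro:F} follows from the estimate
\begin{equation}\label{eq:block}
|\E F_h|\le1-cL^2\ell^{d-2},
\end{equation}
where the expectation is over the $h$th block.

\subsection{Estimate for one block}
We write $p=p_h$, and denote by $W$ the ball of radius $2\ell$ centered at $p$.
The proof of~\eqref{eq:block} consists of five steps.

\step{1} Let $\mathbf b\in[-1,1]^2$ be the coefficients of $\chi_0$ in the block,
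let $A\in[-1,1]^{2\times d}$ be those of $\chi_1,\dots,\chi_d$, and let
$\mathbf e\in[-1,1]^2$ be those of $\chi_{d+1}$. For $q\in W$,
\begin{equation}\label{eq:affine}
\RR(q)=\RR^0(q)+\sigma\,\big(\mathbf b+A\,(q-p)/\ell\big),
\end{equation}
where $\RR^0$ is the map $\RR$ for $\mathbf b=0$, $A=0$. It satisfies (A2). A
level $m$ perturbation changes $\RR$ by $O(\sigma)$. So $\RR^0$ has a zero $q_0$
with $|q_0-p|\le3\ell/4$, and $|\RR|\le C\ell$ on $W$. By (A1), the number
$\mu(q)$ from~\eqref{eq:g-loc} does not depend on the block.

\step{2} Let $|\mathbf e|\le1/2$, and let $F_h^\pm$ be the values of $F_h$ after
the shifts $\mathbf e\mapsto\mathbf e\pm(\eta/\sigma)(1,1)$. These shifts change
$x(q)$ by $\pm\eta\chi((q-p)/\ell)$ and do not change $y(q)$. So
$$
\D:=F_h^+F_h^-\overline{F_h}^{\,2}=\prod_{q\in\P\cap W}D_q^{\pm1},
$$
where $D_q$ is the number $D$ from Lemma~\ref{le:local} for $\mu=\mu(q)$ and
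$\eta'=\eta\chi((q-p)/\ell)$, taken at the point $\RR(q)$. Almost surely,
$y(q)\ne0$ for all these $q$. We shall prove that, for each such $\mathbf e$, the
probability with respect to $(\mathbf b,A)$ satisfies
\begin{equation}\label{eq:prob}
\Prob(|\D-1|\ge1/2)\ge cL^2\ell^{d-2}.
\end{equation}
This implies~\eqref{eq:block}. Indeed, write $\E F_h=|\E F_h|e^{i\phi}$. If
$|\D-1|\ge1/2$, one of the numbers $F_h$, $F_h^\pm$ is at distance at least $1/8$
from $e^{i\phi}$. The shifted $\mathbf e$ stay in $[-1,1]^2$, and so,
by~\eqref{eq:prob}, the event $|F_h-e^{i\phi}|\ge1/8$ has probability at least
$cL^2\ell^{d-2}$. It remains to note that
$\E|F_h-e^{i\phi}|^2=2(1-|\E F_h|)$.

\step{3} Fix $\mathbf e$, and put
$$
Q'=\{q\in Q:\ |q-p|\le\ell,\ |\RR^0(q)|\le\sigma/4\}.
$$
Apply Lemma~\ref{le:orbits}(i) to the balls contained in the set~\eqref{eq:tube}
for $\RR^0$, with the center $q_0$, $s=\ell/4$ and $r=\sigma/4$. We get
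\begin{equation}\label{eq:Q}
\#Q'\ge cJ\ell^{d-2}\sigma^2 .
\end{equation}
For $q\in Q'$, let $\mathcal T_q$ be the set from Lemma~\ref{le:local} for
$\mu=\mu(q)$. Consider the event
$$
\mathcal E_q=\{\RR(q)\in\mathcal T_q,\ \ |A|\le1/(4d)\}.
$$
On $\mathcal E_q$, we have $|D_q-1|\ge1$. Use $\mathbf r=\RR(q)$ and $A$ as
variables instead of $\mathbf b$ and $A$. If $\mathbf r\in\mathcal T_q$ and
$|A|\le1/(4d)$, then $|\mathbf r|\le C\eta^{1/2}=o(\sigma)$,
and~\eqref{eq:affine} gives $|\mathbf b|<1$. Therefore,
\begin{equation}\label{eq:Eq}
\Prob(\mathcal E_q)\ge c\,\eta^{3/2}\sigma^{-2},
\end{equation}
and, conditionally on $\mathcal E_q$, the variables $\mathbf r$ and $A$ are
independent and uniformly distributed in their ranges.

\step{4} Let $\E_q$ be the expectation conditioned on $\mathcal E_q$. We claim
that, uniformly in $q\in Q'$,
\begin{equation}\label{eq:others}
\sum_{q'}\E_q\,M(\RR(q'))=o(1),\qquad t\to\infty,
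\end{equation}
where the sum is over all the other points of $\P\cap W$. Put $s=|q'-q|$ and
$r_s=\sigma s/\ell$. By~\eqref{eq:affine},
$$
\RR(q')=\mathbf r+\Delta+\sigma A(q'-q)/\ell,\qquad\Delta=\RR^0(q')-\RR^0(q).
$$
The last term has norm at most $r_s/4$. For $s>0$, its two components are
independent and have densities bounded by $C/r_s$. So~\eqref{eq:M} gives
\begin{equation}\label{eq:two}
\E_qM(\RR(q'))\le C\min\{\eta^{3/2}r_s^{-2},\ \eta\,r_s^{-1}\}.
\end{equation}
We divide the points $q'$ into five groups and use~\eqref{eq:sizes}. Note that
$r_s\ge t^{-2\beta}$ if $s\ge t^{-\beta}$.

(a) Let $s\ge t^{-\beta}$ and $|\Delta|\ge r_s$. Then $|\RR(q')|\ge r_s/2$.
By~\eqref{eq:M}, these points contribute at most $Ct\,\eta^2t^{8\beta}=o(1)$.

(b) Let $s\ge t^{-\beta}$ and $|\Delta|<r_s$. By the covering property
of~\eqref{eq:tube} and Lemma~\ref{le:orbits}(i), there are at most
$CtS^{d-2}r_S^2$ such points with $S/2\le s\le S$. By~\eqref{eq:two}, they
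contribute at most $Ct\eta^{3/2}S^{d-2}$. As $d\ge3$, the sum over dyadic
$S\le6\ell$ is at most $CL^{10}\ell^{d-2}\le C/L$.

(c) Let $t^{-\kappa}\le s<t^{-\beta}$. By Lemma~\ref{le:orbits}(ii), there are at
most $C(St^\kappa)^d=CS^dt^{1+\beta/2}$ such points with $S/2\le s\le S$.
By~\eqref{eq:two}, they contribute at most $t^{\beta/2+o(1)}S^{d-2}$. The sum
over dyadic $S\le2t^{-\beta}$ is at most $t^{-\beta/2+o(1)}$.

(d) Let $\rho\le s<t^{-\kappa}$. There are at most $C$ such points.
By~\eqref{eq:two}, each contributes at most
$C\eta\ell/(\sigma\rho)=t^{-1/15+o(1)}$.

(e) Let $s<\rho$. The pair $(k,k')$ being admissible, there is at most one such
point. As $|x(q)|\le C\eta$ on $\mathcal E_q$, we have
$|x(q')|\ge\frac12L^{1/2}\eta$, and so $M(\RR(q'))\le4/L$.

This proves~\eqref{eq:others}.

\step{5} Let $\mathcal E_q'$ be the part of $\mathcal E_q$ where
$\sum_{q'}|D_{q'}-1|\le1/2$, the sum being the same as in~\eqref{eq:others}. By
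Lemma~\ref{le:local}, \eqref{eq:others} and the Markov inequality,
$\Prob(\mathcal E_q')\ge\frac12\Prob(\mathcal E_q)$. On $\mathcal E_q'$, we have
$|D_q-1|\ge1$, while the product of the other factors of $\D$ is within $1/2$ of
one. So the events $\mathcal E_q'$, $q\in Q'$, are disjoint, and
$|\D-1|\ge1/2$ on each of them. By~\eqref{eq:Q}, \eqref{eq:Eq}
and~\eqref{eq:eta},
$$
\Prob(|\D-1|\ge1/2)\ge cJ\eta^{3/2}\ell^{d-2}=cL^2\ell^{d-2}.
$$
This is~\eqref{eq:prob}. The proofs of Proposition~\ref{pro:F} and
Theorem~\ref{th:key} are complete.\qed

\end{document}
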